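# Differentiable stochastic flows for reaction–diffusion equations with nonlinear multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Itô reaction–diffusion equations with nonlinear multiplicative noise generate Fréchet differentiable stochastic flows and random dynamical systems. The coefficients need only be locally $C^{1,\alpha}$ for some $\alpha>0$, as in Kunita's finite-dimensional theory. The result holds in every space dimension under the reinforced Dalang condition, and includes space-time white noise in dimension one. For scalar equations the only further hypothesis is the necessary one, that individual solutions do not explode. For systems we give a growth condition that allows superlinear noise.

## 1. Introduction

Consider the Itô equation
$$\partial_tu=\mathcal Lu+f(u)+\sum_{j=1}^n\sigma_j(u)\dot W^j,\qquad u(t,x)\in\mathbb R^m. \tag{1}$$
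Itô theory solves (1) outside a null set that depends on the initial condition. It is a long-standing problem whether the solutions can be assembled into a continuous flow. The finite-dimensional proof uses Kolmogorov's continuity theorem, which fails for an infinite-dimensional parameter. Even linear evolution equations need not have a flow [DZ, §9.1.2]. Esquivel and Weber [EW] describe the problem for (1) as open in most cases, already for scalar equations on the circle.

### 1.1 Previous results

Linear noise is treated in [MZZ, GP], among other works. For nonlinear noise, the known general results use pathwise solution theories.

- Rough paths give flows for finite-dimensional noise and three times differentiable coefficients [HN].
- Hairer and Pardoux [HP] give a local pathwise theory for space-time white noise.
- Esquivel and Weber [EW, Corollary 1.3] construct a global flow for the scalar Allen–Cahn equation on the circle with space-time white noise. They require $\sigma\in C_b^5$, and $\sigma\in C_b^6$ for differentiability.
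- Following [CFW, SZZ], Esquivel and Schwarzfischer [ES] prove global pathwise bounds in the full subcritical regime. Their equation is scalar and periodic, the drift is linear, and $\sigma$ is bounded with sufficiently many bounded derivatives. That number of derivatives diverges at criticality. See [GV] for associated random dynamical systems.

These theories also apply to noises that are not white in time, which we do not consider.

### 1.2 Setting

Let $\mathbb T=(\mathbb R/\mathbb Z)^d$ and let $D\subset\mathbb T$ be open. Let $X$ be the space of continuous maps $\mathbb T\to\mathbb R^m$ vanishing off $D$, with the supremum norm $\|\cdot\|$. Let $g_t$ be the heat kernel on $\mathbb T$ with some fixed diffusivity. We assume the following throughout.

**(S)** $S_t=e^{t\mathcal L}$ is a strongly continuous semigroup on $X$. It acts componentwise through jointly continuous kernels $G_t(x,y)\ge0$, $t>0$, that vanish off $D\times D$ and satisfy $\int G_t(x,y)\,dy\le1$. For some $\eta>0$ and all $t\le1$,
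$$G_t(x,y)\le Cg_t(x-y),$$
$$|G_t(x,y)-G_t(x',y)|\le C\Big(\frac{|x-x'|}{\sqrt t}\Big)^{\eta}\big(g_t(x-y)+g_t(x'-y)\big).$$

This covers the Laplacian on $\mathbb T$ and the Dirichlet Laplacian on a smooth bounded domain. By the Nash–Aronson estimates, it also covers uniformly elliptic divergence-form operators on $\mathbb T$ with bounded measurable coefficients.

**(N)** The $W^j$ are independent centred Gaussian noises, white in time, with spatial covariance measures $\Gamma_j(dy,dy')$. For some $\beta\in[0,2)$, the measure $\Gamma=\sum_j|\Gamma_j|$ satisfies
$$\Gamma\big(B(x,r)\times B(x',r)\big)\le Cr^{2d-\beta}\qquad(x,x'\in\mathbb T,\ r\le1).$$
We put $\kappa=(2-\beta)/4$.

Space-time white noise in $d=1$ has $\kappa=1/4$. Any noise with bounded covariance has $\kappa=1/2$. For a nonnegative homogeneous covariance, (N) is the reinforced Dalang condition.

**(C)** The maps $f,\sigma_j:\mathbb R^m\to\mathbb R^m$ are $C^1$, with locally $\alpha$-Hölder derivatives, for some $\alpha\in(0,1]$.

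We work on the canonical space of the two-sided noise, with its filtration $(\mathcal F_t)$ and shifts $\theta_r$. A *solution* is a maximal mild solution with continuous paths in $X$, started at a deterministic time $s$ from an $\mathcal F_s$-measurable datum. We use the standard theory of such solutions: existence up to explosion of the norm, uniqueness up to stopping times, and the Markov property [Wa, Da, DZ].

### 1.3 The result

For systems we use a growth condition.

**(G)** There are $\lambda,\mu\ge0$, $q\ge1$ and $c,C>0$ such that, for $R\ge1$ and $|v|\le R$,
$$|Df(v)|\le CR^\lambda,\qquad |D\sigma_j(v)|\le CR^{\kappa\lambda},\qquad |\sigma_j(v)|\le CR^\mu,$$
$$v\cdot f(v)\le C(1+|v|^2)-c|v|^{q+1},\qquad \mu+(1-\kappa)\lambda<q.$$
Moreover, the $\alpha$-Hölder constants of $Df$ and $D\sigma_j$ on $\{|v|\le R\}$ grow at most polynomially in $R$.

The case $q=1$ requires no damping.

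**Theorem.** *Assume (S), (N), (C), and one of the following:*

- **(A)** *$m=1$, and for each deterministic initial condition the solution is almost surely global;*
- **(B)** *$m$ is arbitrary and (G) holds.*

*Then there are a shift-invariant set $\Omega_*$ of full measure and measurable random maps $\Phi_{s,t}(\omega):X\to X$, for $s\le t$ and $\omega\in\Omega_*$, with the following properties.*

1. *For each $s$ and each $\mathcal F_s$-measurable $\phi$, the process $t\mapsto\Phi_{s,t}(\phi)$ is almost surely the solution started from $\phi$ at time $s$.*
2. *For every $\omega\in\Omega_*$, the map $(s,t,\phi)\mapsto\Phi_{s,t}(\phi)$ is continuous, and*
$$\Phi_{s,s}=\mathrm{id},\qquad \Phi_{r,t}\circ\Phi_{s,r}=\Phi_{s,t},\qquad \Phi_{s+r,t+r}(\omega)=\Phi_{s,t}(\theta_r\omega).$$
3. *Each $\Phi_{s,t}(\omega)$ is Fréchet differentiable. On bounded sets its derivative is bounded and $\alpha'$-Hölder for every $\alpha'<\alpha$. For $s<t$, $\Phi_{s,t}$ maps bounded sets to precompact sets.*
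4. *In case (B) with $q>1$, the set $\Phi_{s,t}(X)$ is precompact for $s<t$. There is a compact invariant random set that attracts all of $X$ in the pullback sense.*

Here is what this adds to §1.1.

- **Regularity.** For Allen–Cahn with white noise, $C_b^5$ and $C_b^6$ are both replaced by $C^{1,\alpha}_{\rm loc}$. The required regularity does not increase with the roughness of the noise. The flow also extends to $L^\infty$, the state space of [EW]; see the end of §5.
- **Scalar equations.** Case (A) is a necessary and sufficient condition. It includes all $C^{1,\alpha}_{\rm loc}$ coefficients of linear growth. By [Sa], for white noise on the circle it includes $f=0$ and $|\sigma(v)|\le C(1+|v|^{3/2})$.
- **Systems.** Case (B) includes all undamped systems with coefficients in $C_b^{1,\alpha}$. For the vector Allen–Cahn equation with white noise ($q=3$, $\lambda=2$), it allows every $\mu<3/2$.
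- **Geometry.** Dirichlet conditions, rough elliptic operators and inhomogeneous noises are allowed.

We do not treat merely Lipschitz coefficients, unbounded domains, or undamped systems whose noise grows linearly.

### 1.4 Method

Fang, Imkeller and Zhang [FIZ], building on [IS], construct flows for locally Lipschitz SDEs. They cut off at radius $R$ and prove two-point moment bounds that are explicit in the exponent $p$ and in the local Lipschitz constants. They then tie a dyadic time mesh to the cutoff, so that tail bounds absorb those constants. We follow this scheme. Indeed, for $\kappa=1/2$, $q=1$ and $\mu=0$, condition (G) gives the exponents $|Df|\lesssim R^{2-\varepsilon}$ and $|D\sigma|\lesssim R^{1-\varepsilon}$ of [FIZ, Theorem 1.7].

Here the explicit dependence on $p$ also replaces Kolmogorov's theorem. The difference of two solutions solves a linear equation with a random potential. Its $k$-th Picard term has $L^p$ norm $O(p^{k/2})$, so a maximum over $e^p$ predictable potentials costs only $p^{k/2}$. The main new point is that, locally and to accuracy $\varepsilon$, all bounded solutions are represented by $\exp(C\log^N(1/\varepsilon))$ *predictable* fields. This counting bound and the two-point bound are proved together, by induction from small time scales to large ones.

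## 2. Linear estimates

Write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Put $\sigma_0=f$ and $W^0(dr,dz)=dr\,dz$. We may assume $\eta\le\kappa$. We always take jointly measurable versions of stochastic integrals.

Cutting $\mathbb T$ into cubes of side about $\sqrt\tau$, we obtain from (N)
$$\iint g_\tau(z-x)g_\tau(z'-x')\,\Gamma(dz,dz')\le C\tau^{-\beta/2}\qquad(\tau\le2).$$
The Burkholder–Davis–Gundy constant for continuous martingales is $O(\sqrt p)$ for $p\ge2$ [CK]. Suppose that $F$ is predictable and $\|F(r,\cdot)\|_p\le g_{\tau(r)}*\varrho_r$ for finite measures $\varrho_r$. Minkowski's inequality then gives
$$\Big\|\int_s^t\!\!\int F\,dW^j\Big\|_p\le C\sqrt p\,\Big(\int_s^t\tau(r)^{-\beta/2}\varrho_r(\mathbb T)^2\,dr\Big)^{1/2}\qquad(j\ge1). \tag{2}$$
For $j=0$ the bound is $\int_s^t\varrho_r(\mathbb T)\,dr$.

Fix $L_0,L_1\ge1$. For a tuple $a=(a^0,\dots,a^n)$ of $m\times m$ matrices put
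$$[a]=\max\Big(\frac{|a^0|}{2L_0},\ \max_{j\ge1}\frac{|a^j|}{2L_1}\Big).$$
A *potential* is a predictable field $a(t,x)$ of such tuples with $[a]\le1$. The Picard kernels of the linear equation
$$w(t,x)=S_{t-s}w(s)(x)+\sum_{j=0}^n\int_s^t\!\!\int G_{t-r}(x,z)\,a^j(r,z)w(r,z)\,W^j(dr,dz) \tag{3}$$
are $K_0^a(s,t;x,y)=G_{t-s}(x,y)\,\mathrm{Id}$ and
$$K_{k+1}^a(s,t;x,y)=\sum_{j=0}^n\int_s^t\!\!\int G_{t-r}(x,z)\,a^j(r,z)K_k^a(s,r;z,y)\,W^j(dr,dz).$$
We write $K_k^a(I)$ when $I=[s,t]$, and identify kernels with operators.

For $h\le1$ and $o\in\mathbb T$, put $\Psi(x)=\exp(|x-o|/\sqrt h)$ and
$$|K|_h=\sup_x\int|K(x,y)|e^{|x-y|/\sqrt h}\,dy,\qquad |K|_{h,o}=\sup_{|x-o|\le\sqrt h}\int|K(x,y)|\Psi(y)\,dy.$$
The norm $|\cdot|_h$ is submultiplicative, decreases in $h$, and dominates the operator norm on $X$. If $|w|\le\Psi$, then $|Kw|\le|K|_h\Psi$. By (S), there is $C_0\ge1$ with $|G_t|_h\le C_0$ for $t\le h$. Finally,
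$$|K|_h\le e\max_o|K|_{h,o}, \tag{4}$$
where $o$ runs over a $\sqrt h$-net of $\mathbb T$ with at most $Ch^{-d/2}$ points.

**Lemma 1.** *Let $I=[s,s+h]$, $\delta=L_0h+L_1h^\kappa$ and $p\ge p_0:=2d/\eta$. If $a,b$ are potentials with $[a-b]\le\varepsilon\Psi$ on $I\times\mathbb T$, then*
$$\big\|\,|K_k^a(I)-K_k^b(I)|_{h,o}\big\|_p\le\varepsilon\,(C\sqrt p\,\delta)^k\qquad(k\ge1). \tag{5}$$
*If $F$ is predictable, $|F|\le\varepsilon\Psi$ and $j\ge1$, then*
$$\Big\|\sup_{|x-o|\le\sqrt h}\Big|\int_I\!\int G_{s+h-r}(x,z)F\,dW^j\Big|\,\Big\|_p\le C\varepsilon\sqrt p\,h^\kappa. \tag{6}$$
*The constant depends only on (S), (N), $m$ and $n$.*

*Proof.* Put $\bar g_t=g_{2t}$. For $t\le h$ we have $g_t(x-z)\Psi(z)\le C\Psi(x)\bar g_t(x-z)$. Periodising the Gaussian bridge identity gives
$$\bar g_{t-r}(x-z)\,\bar g_{r-s}(z-y)=(\bar g_{\tau(r)}*\varrho_r)(z),$$
where $\tau(r)=(t-r)(r-s)/(t-s)$ and $\varrho_r$ is a positive measure of mass $\bar g_{t-s}(x-y)$.

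Let $i\in\{0,1\}$ and suppose that $\|F^j(r,z,y)\|_p\le L_{j\wedge1}\Psi(z)^i\,\bar g_{r-s}(z-y)$. Put
$$\mathcal IF(t,x,y)=\sum_j\int_s^t\!\!\int G_{t-r}(x,z)F^j(r,z,y)\,W^j(dr,dz).$$
Since $\int_s^t\tau(r)^{-\beta/2}dr\le Ch^{2\kappa}$ for $t\in I$, (2) yields
$$\|\mathcal IF(t,x,y)\|_p\le C\sqrt p\,\delta\,\Psi(x)^i\,\bar g_{t-s}(x-y). \tag{7}$$
At $t=s+h$ we also have $\int_s^t(t-r)^{-\eta}\tau(r)^{-\beta/2}dr\le Ch^{2\kappa-\eta}$. So the Hölder bound in (S) controls the increment of $\mathcal IF$ between $x$ and $x'$. Its $L^p$ norm is at most $(|x-x'|/\sqrt h)^\eta$ times the sum of the right sides of (7) at $x$ and at $x'$.

Induction with $i=0$ gives $\|K_k^a\|_p\le C(C\sqrt p\,\delta)^k\bar g_{t-s}(x-y)$. Next,
$$K_{k+1}^a-K_{k+1}^b=\mathcal I\big((a-b)K_k^a+b(K_k^a-K_k^b)\big).$$
Induction with $i=1$ therefore gives, with a larger $C$,
$$\|(K_k^a-K_k^b)(s,t;x,y)\|_p\le\varepsilon(C\sqrt p\,\delta)^k\,\Psi(x)\,\bar g_{t-s}(x-y),$$
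together with the corresponding increment bound at $t=s+h$.

Integrate these bounds against $\Psi(y)\,dy$. Then apply Kolmogorov's dyadic argument to the resulting $L^1(\Psi\,dy)$-valued process indexed by $x\in B(o,\sqrt h)$. It costs a factor $C\sum_l2^{l(d/p-\eta)}$, which is bounded for $p\ge p_0$. This proves (5). The proof of (6) is the same, with $\tau(r)=s+h-r$ and no variable $y$. ∎

We also use three standard facts. Each holds almost surely for fixed potentials and intervals.

**(F1)** If $I'$ and $I''$ are the left and right halves of $I$, then $K_k^a(I)=\sum_{i=0}^kK_i^a(I'')K_{k-i}^a(I')$. This follows by induction, splitting the outer integral at the midpoint and using stochastic Fubini.

**(F2)** If $\delta$ is below a fixed constant, $J^a(I)=\sum_kK_k^a(I)$ converges in $|\cdot|_h$, by (5) with $b=0$. For bounded $\mathcal F_s$-measurable $w(s)$, the solution of (3) satisfies $w(s+h)=J^a(I)w(s)$, because this series is its Picard series.

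**(F3)** On the event that $a=b$ on $I\times\mathbb T$, we have $K_k^a(I)=K_k^b(I)$. This follows by induction, because a continuous martingale started at zero vanishes where its quadratic variation does. The event need not be $\mathcal F_s$-measurable.

## 3. An estimate uniform over all solutions

For a solution $u$, define pathwise
$$Z_{s,t}[u]=u(t)-S_{t-s}u(s)-\int_s^tS_{t-r}f(u(r))\,dr.$$
Let $R,L_0,L_1,M,\Lambda\ge1$ be such that, on $\{|v|\le R\}$,
$$|Df|\le L_0,\qquad |D\sigma_j|\le L_1,\qquad |\sigma_j|\le M\qquad(j\ge1),$$
and the $\alpha$-Hölder constants of $Df$ and $D\sigma_j$ are at most $\Lambda$. A *scale* is a number $2^{-i}$ with $i\ge2$.

**Proposition 2.** *Fix $T\ge1$ and $\gamma\in(0,\kappa/2)$. There are $h_*,C>0$, depending only on $T,\gamma,\alpha,m,n$, (S) and (N), with the following property. Let $h_0\le h_*$ be a scale such that*
$$L_0h_0+L_1h_0^\kappa\le h_0^{2\gamma},\qquad R\Lambda\le h_0^{-1/\gamma}. \tag{8}$$
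*Let $\mathcal U$ be a countable family of solutions. With probability at least $1-2h_0$, the following holds for all $[s,t]\subset[-T,T]$ of length at most $h_0$, and all $u,u',v,v'\in\mathcal U$ that are defined and bounded by $R$ on $[s,t]$.*

- **(a)** $\|Z_{s,t}[u]\|\le CM(t-s)^{\kappa-\gamma}$.
- **(b)** *There are linear operators $J_{s,t}[u,u']$ on $X$, of norm at most $2$, with*
$$u(t)-u'(t)=J_{s,t}[u,u']\big(u(s)-u'(s)\big).$$
- **(c)** $\|J_{s,t}[u,u']-J_{s,t}[v,v']\|\le C\Lambda\sup_{[s,t]}\big(\|u-v\|+\|u'-v'\|\big)^{\alpha(1-\gamma)}$.

*Proof.* Condition (8) persists at all scales $h\le h_0$. In particular $\delta\le h^{2\gamma}$ in Lemma 1, and (F2) applies if $h_*$ is small. Until Step 4 we assume that $\mathcal U$ is finite and ordered. No constant will depend on $\mathcal U$. We extend solutions by zero outside their intervals of existence.

Let $\chi$ be the radial retraction onto $\{|v|\le R\}$. For predictable fields $y,y'$, define the potential
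$$a^j[y,y']=\int_0^1D\sigma_j\big(\chi(y'+r(y-y'))\big)\,dr.$$
It satisfies $[a]\le1/2$ and
$$\big[a[u,u']-a[y,y']\big]\le\Lambda\big(|u-y|+|u'-y'|\big)^\alpha. \tag{9}$$
While $u$ and $u'$ are bounded by $R$, their difference solves (3) with potential $a[u,u']$.

For a dyadic interval $I=[s,s+h]$ put $\hat I=[s-h,s+h]$. We consider only intervals with $h\le h_0$ and $\hat I\subset[-T,T]$. Call $u\in\mathcal U$ *$I$-good* if it is defined and bounded by $R$ on $\hat I$. The *$I$-good potentials* are $0$ and the $a[u,u']$ with $u,u'$ both $I$-good. By (F2) and uniqueness up to stopping times, almost surely
$$(u-u')(s+h)=J^{a[u,u']}(I)\,(u-u')(s)\qquad\text{for $I$-good }u,u'. \tag{10}$$

Put $d_I(a,b)=\sup_{I\times\mathbb T}[a-b]$, which is at most $1$ for these potentials. Consider the following events. In each, $I$ ranges over the dyadic intervals of length $h$, and $a,b,u$ are $I$-good:
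$$E_k(h):\quad |K_k^a(I)-K_k^b(I)|_h\le h^{\gamma k}\,d_I(a,b)^{1-\gamma}\ \text{ for all }I,a,b\qquad(k\ge1),$$
$$E_0(h):\quad \|Z_I[u]\|\le Mh^{\kappa-\gamma}\ \text{ for all }I,u.$$
Choose $k_0\ge1$ such that $2C_0+2k\le2^{\gamma k}$ for $k>k_0$. Put $E(h)=\bigcap_{k\le k_0}E_k(h)$.

**Step 1: chaining over predictable nets.** Put $N=1+3d/2$ and $\varepsilon_i=(h^{1/\gamma}2^{-i-1})^{1/\alpha}$. Say that an event $E$ *has nets at scale $h$* if, for each $I$ of length $h$, each $o$ and each $i\ge0$, there is a deterministic finite list $\mathcal Y_i$ of predictable fields such that:

- $\log\#\mathcal Y_i\le C(i+\log(1/h))^N$;
- almost surely on $E$, every $I$-good $u$ satisfies $|u-y|\le\varepsilon_i\Psi$ on $I\times\mathbb T$ for some $y\in\mathcal Y_i$.

The choice of $y$ may depend on all of $\omega$. We claim that then
$$P\big(E\setminus E_k(h)\big)\le C_kh^2\qquad(k\ge0). \tag{11}$$

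Whenever $2^i/h\ge\#\mathcal U$, we may and do take $\mathcal Y_i=\mathcal U$. Let $\mathcal A_i$ consist of $0$ and the $a[y,y']$ with $y,y'\in\mathcal Y_i$. By (8) and (9), on $E$ each $I$-good potential $a$ has approximations $\pi_ia\in\mathcal A_i$ with $[a-\pi_ia]\le2^{-i}\Psi$. For large $i$ we take $\pi_ia=a$.

Fix $k\ge1$. Let $\xi_i$ be the maximum of $|K_k^a(I)-K_k^b(I)|_{h,o}$ over those pairs $a,b\in\mathcal A_i\cup\mathcal A_{i+1}$ for which
$$[a-b]\le3\cdot2^{-i}\Psi\quad\text{on }I\times\mathbb T. \tag{12}$$
This condition is random, so Lemma 1 does not apply directly. For a fixed pair, let $\tilde b$ equal $b$ at the points $(t,x,\omega)$ where the inequality holds, and $a$ elsewhere. Then $\tilde b$ is a potential, and (5) applies to $(a,\tilde b)$. On the event (12) we have $K_k^{\tilde b}=K_k^b$, by (F3).

Fix $p\ge p_0$ with $\gamma p\ge4+d/2$, and put $p_i=p+(i+\log(1/h))^N$. The number of pairs is at most $e^{Cp_i}$. Hence
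$$\|\xi_i\|_p\le\|\xi_i\|_{p_i}\le C_k2^{-i}p_i^{k/2}h^{2\gamma k}.$$
Consequently $\Xi=\sum_i2^{i(1-\gamma)}\xi_i$ satisfies
$$\|\Xi\|_p\le C_kh^{2\gamma k}\log^{Nk/2}(1/h).$$

On $E$, let $a,b$ be $I$-good with $d_I(a,b)\le2^{-i}$. The pair $(\pi_ia,\pi_ib)$ satisfies (12). The pairs $(\pi_la,\pi_{l+1}a)$ and $(\pi_lb,\pi_{l+1}b)$ satisfy it at level $l$. Thus
$$|K_k^a(I)-K_k^b(I)|_{h,o}\le\xi_i+2\sum_{l\ge i}\xi_l\le3\cdot2^{-i(1-\gamma)}\,\Xi.$$
Optimising $i$ gives the bound $6\,d_I(a,b)^{1-\gamma}\,\Xi$.

By (4), failure of $E_k(h)$ on $E$ forces $6e\,\Xi>h^{\gamma k}$ for one of at most $Ch^{-1-d/2}$ pairs $(I,o)$. Markov's inequality gives (11).

For $k=0$, note that when $u$ is $I$-good, $Z_I[u]$ is the stochastic convolution of the fields $\sigma_j(\chi(u))$. These are bounded by $M$. They are approximated by the $\sigma_j(\chi(y))$, $y\in\mathcal Y_i$, within $L_1\varepsilon_i\Psi\le2^{-i}\Psi$. The same chain, with (6) in place of (5), bounds all these convolutions on $B(o,\sqrt h)$ by a variable of $L^p$ norm at most $CMh^\kappa\log^{N/2}(1/h)$. This gives (11) for $k=0$.

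If $h\le1/\#\mathcal U$, the whole space $\Omega$ has nets, namely $\mathcal Y_i=\mathcal U$. By Borel–Cantelli,
$$\text{almost surely, for each }k,\ E_k(h)\text{ holds at all sufficiently small scales.} \tag{13}$$
The threshold in (13) depends on $\mathcal U$. The next steps remove this dependence.

**Step 2: finitely many orders control all orders.** We claim that almost surely on $\bigcap_{\tau\le h}E(\tau)$, the event $E_k(\tau)$ holds for all $k$ and all scales $\tau\le h$. The argument is that of Lyons' extension theorem [Ly].

Let $k>k_0$ and assume the claim for lower orders. Suppose that $E_k(\tau/2)$ holds. An $I$-good potential is good for both halves of $I$. Comparison with the zero potential shows that its kernels of order $1\le i\le k$ on these halves have norm at most $(\tau/2)^{\gamma i}$. By (F1), for $|I|=\tau$,
$$|K_k^a(I)-K_k^b(I)|_\tau\le(2C_0+2k)(\tau/2)^{\gamma k}d_I(a,b)^{1-\gamma}\le\tau^{\gamma k}d_I(a,b)^{1-\gamma}.$$
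So $E_k(\tau)$ holds. This induction over scales starts by (13), and the claim follows.

Take $h_*^\gamma\le1/2$ and sum over $k$. For $|I|=\tau\le h$ and $I$-good $a,b$, we get
$$|J^a(I)-G_\tau|_\tau\le2\tau^\gamma,\qquad |J^a(I)-J^b(I)|_\tau\le2\tau^\gamma d_I(a,b)^{1-\gamma}. \tag{14}$$

**Step 3: the event $E=\bigcap_{\tau<h}E(\tau)$ has nets at scale $h$.** The count resembles entropy estimates for deterministic parabolic equations [CE]. The additional requirement here is predictability. We obtain it by labelling solutions with residues, as in coding with side information [WZ].

Fix $I=[s,s+h]$, a centre $o$, and a power of two $\ell\ge2$. Put
$$\tau=h/\ell,\qquad t_\nu=s-h/2+\nu\tau,\qquad \rho_\nu=2R\,2^{-\nu}\qquad(0\le\nu\le3\ell/2).$$
Let $c\in(0,1)$ be a small constant, chosen below, and fix an integer $Q>(C_0+1)/c+1$. Let $\mathcal N$ be a $c\sqrt\tau$-net of the ball $V=B(o,2\ell\sqrt h)$, with $\#\mathcal N\le C\ell^{3d/2}$.

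The *label* of $u\in\mathcal U$ at time $t_{\nu+1}$ is the array
$$\Big(\Big\lfloor\frac{u(t_{\nu+1},z)}{c\rho_\nu\Psi(z)}\Big\rfloor\bmod Q\Big)_{z\in\mathcal N},$$
computed componentwise. It is $\mathcal F_{t_{\nu+1}}$-measurable. Call $u$ *alive at $t$* if it is defined and bounded by $R$ on $[s-h,t]$.

*Claim.* On $E$, suppose that $u,u'$ are alive at $t\in[t_\nu,t_{\nu+1}]$ and have equal labels at $t_1,\dots,t_\nu$. Then $w=u-u'$ satisfies
$$|w(t_\nu)|\le\rho_\nu\Psi,\qquad |w(t)|\le C\rho_\nu\Psi. \tag{15}$$

Both solutions are good for every dyadic subinterval of $[t_0,t]$ of length at most $\tau$. So (10) and (14) apply on these intervals.

The first bound in (15) is trivial for $\nu=0$. Suppose it holds at $t_\nu$, and that $u,u'$ are alive with equal labels at $t_{\nu+1}$. Then
$$w(t_{\nu+1})=S_\tau w(t_\nu)+\mathcal E,\qquad |\mathcal E|\le2\tau^\gamma\rho_\nu\Psi.$$
In particular $|w(t_{\nu+1})|\le(C_0+1)\rho_\nu\Psi$. The integer parts in the two labels therefore differ by less than $Q$. Being congruent, they are equal. Hence
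$$|w(t_{\nu+1},z)|\le\sqrt m\,c\rho_\nu\Psi(z)\qquad(z\in\mathcal N).$$

For $x\in V$, choose $z\in\mathcal N$ with $|x-z|\le c\sqrt\tau$. By (S), the values of $S_\tau w(t_\nu)$ at $x$ and $z$ differ by at most $Cc^\eta\rho_\nu\Psi(x)$. Thus
$$|w(t_{\nu+1},x)|\le C(c+c^\eta+\tau^\gamma)\rho_\nu\Psi(x),$$
with $C$ independent of $c$. This is at most $\rho_{\nu+1}\Psi(x)$ once $c$ and $h_*$ are small. For $x\notin V$ we simply have
$$\rho_{\nu+1}\Psi(x)\ge2R\,2^{-2\ell}e^{2\ell}\ge2R\ge|w(t_{\nu+1},x)|.$$
This proves the first bound.

For the second bound, by continuity we may take $t$ dyadic. Write $[t_\nu,t]$ as a union of dyadic intervals $I_l$ of distinct lengths. Expand the product of the operators $J(I_l)$ around the $G_{|I_l|}$, merging consecutive heat kernels. By (14), the product has $|\cdot|_h$-norm at most $C_0\prod_l(1+2C_0|I_l|^\gamma)\le C$. The claim follows.

Now take any deterministic word of $3\ell/2$ labels, and define a field $y$ as follows. For $t\in(t_\nu,t_{\nu+1}]$, let $y(t)=u'(t)$, where $u'$ is the first member of $\mathcal U$ that is alive at $t$ and whose first $\nu$ labels match the word. If there is none, let $y(t)=0$. The indicator of being alive is adapted and left-continuous, so $y$ is predictable.

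The number of words is at most $Q^{2m\ell\,\#\mathcal N}\le\exp(C\ell^N)$, whatever the size of $\mathcal U$. Let $u$ be $I$-good and take the word formed by its own labels. At each time $u$ is itself a candidate for $u'$. On $E$, (15) gives
$$|u-y|\le CR\,2^{-\ell/2}\,\Psi\quad\text{on }I\times\mathbb T.$$
Since $R\le h^{-1/\gamma}$, this is at most $\varepsilon_i\Psi$ for some $\ell\le C(i+\log(1/h))$. These fields form the required $\mathcal Y_i$.

**Step 4: induction over scales.** By Steps 1 and 3, if $h_*$ is small,
$$P\Big(\bigcap_{\tau<h}E(\tau)\setminus E(h)\Big)\le Ch^2\le h\qquad(h\le h_0).$$
If some $E(h)$ fails, then by (13) there is almost surely a smallest such scale. Therefore
$$P\Big(\bigcap_{h\le h_0}E(h)\Big)\ge1-2h_0.$$
These events decrease as $\mathcal U$ grows. So for countable $\mathcal U$ too, with probability at least $1-2h_0$, the statements (10), (14) and $E_0(h)$ hold at all scales up to $h_0$.

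**Step 5: arbitrary intervals.** The maximal dyadic intervals $I$ with $\hat I\subset[s,t]$ tile $(s,t)$. They accumulate only at the endpoints, and there are at most four of each length. By continuity, $Z_{s,t}[u]=\sum_IS_{t-\max I}Z_I[u]$. This gives (a).

Let $s'<t'$ be endpoints of tiles, and form the time-ordered product
$$S_{t-t'}\Big(\prod_{I\subset[s',t']}J^{a[u,u']}(I)\Big)S_{s'-s}.$$
By (14), its operator norm is at most $\prod_I(1+2|I|^\gamma)$, which is at most $2$ for small $h_*$. Adding one tile $I$ changes it by at most $4|I|^\gamma$. It therefore converges in norm as $s'\downarrow s$ and $t'\uparrow t$. Call the limit $J_{s,t}[u,u']$.

Part (b) follows from (10) and the continuity of $u-u'$. Part (c) follows by telescoping the product and using (14) and (9). ∎

For fixed $R$, condition (8) holds at all small scales. So, almost surely, the conclusions of Proposition 2 hold for every integer $R$ and $T$ with some random $h_0>0$. In particular,
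$$\|u(t)-S_{t-s}u(s)\|\le C_{R,T}\,(t-s)^{\kappa/2} \tag{16}$$
whenever $t-s\le h_0$ and $u\in\mathcal U$ is bounded by $R$ on $[s,t]\subset[-T,T]$.

## 4. Uniform non-explosion

We prove the following under either hypothesis of the theorem.

**(U)** For every countable family $\mathcal U$ of solutions, almost surely, for all $T$ and $r$, the members started in $[-T,T]$ from data of norm at most $r$ exist and are uniformly bounded up to time $T$.

### 4.1 Scalar equations

We use order preservation, as do [YO] for SDEs and [ES] for singular SPDEs. The comparison principle is classical for white noise [Mu]. We include a proof in our setting.

**Lemma 3.** *Let $m=1$, let $u,u'$ be solutions, and fix $s$. Almost surely, if both exist at time $s$ and $u(s)\ge u'(s)$, then $u\ge u'$ afterwards for as long as both exist.*

*Proof.* By localisation it suffices to show that the solution $w$ of (3) is nonnegative on $[s,s+1]$. Here $0\le w(s)\in X$ is bounded, and $a$ is bounded and continuous in $x$.

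First replace $W^j$, $j\ge1$, by $W^{j,\varepsilon}=g_\varepsilon*W^j$, and call the solution $w^\varepsilon$. For each $x$,
$$Y_t(x)=\int_s^ta^0(r,x)\,dr+\sum_{j\ge1}\int_s^ta^j(r,x)\,W^{j,\varepsilon}(dr,x)$$
is an Itô process with bounded coefficients. Starting from $w(s)$, let $v$ solve $dv(x)=v(x)\,dY(x)$ between the points of the grid $s+\tau\mathbb N$, and apply $S_\tau$ at each grid point after $s$. Both operations preserve nonnegativity. Writing $\underline r$ for the last grid point not exceeding $r$,
$$v(t)=S_{\underline t-s}w(s)+\int_s^tS_{\underline t-\underline r}\big(v(r)\,dY_r\big).$$
Subtract the equation for $w^\varepsilon$, and put $\Delta(t)=\sup_x\|v(t,x)-w^\varepsilon(t,x)\|_2^2$. The covariance is bounded and $G_r$ is continuous for $r>0$. Hence $\Delta(t)\le o(1)+C_\varepsilon\int_s^t\Delta(r)\,dr$ as $\tau\to0$. Gronwall's lemma gives $w^\varepsilon\ge0$.

The mollified noises satisfy (N) uniformly in $\varepsilon$. Moreover,
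$$\int F\,dW^{j,\varepsilon}-\int F\,dW^j=\int(g_\varepsilon*F-F)\,dW^j.$$
For $F(r,z)=G_{t-r}(x,z)a^j(r,z)w(r,z)$, this tends to zero in $L^2$, uniformly in $(t,x)$. Indeed, the times $r>t-\tau$ contribute $O(\tau^\kappa)$ by (2). The remainder tends to zero by continuity in $z$ and dominated convergence. Thus $\Delta'(t)=\sup_x\|w^\varepsilon(t,x)-w(t,x)\|_2^2$ satisfies
$$\Delta'(t)\le o(1)+C\int_s^t(t-r)^{-\beta/2}\Delta'(r)\,dr.$$
So $w^\varepsilon\to w$, and $w\ge0$. ∎

*Proof of (U) under (A).* Fix integers $T,r$ and consider the members of $\mathcal U$ specified in (U). By (16) and a first-exit argument, there is a random $\tau_0>0$ such that each stays bounded by $r+1$ for time $\tau_0$ after its start.

For a scale $\tau$ and $t\in\tau\mathbb Z$, let $\mathcal V_{t,\tau}$ be the set of values $u(t)$ of those members that start in $[t-2\tau,t-\tau]$. Let $\phi_{t,\tau}$ be the pointwise supremum of their absolute values if this belongs to $X$, and $0$ otherwise. It is $\mathcal F_t$-measurable. By (A) and the Markov property, the countably many solutions started at $t$ from $\pm\phi_{t,\tau}$ are almost surely all global.

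Now take $2\tau\le\tau_0$. By (16), for every small $\varepsilon$ the set $\mathcal V_{t,\tau}$ lies within $C\varepsilon^{\kappa/2}$ of the image of a ball under the compact operator $S_\varepsilon$. So $\mathcal V_{t,\tau}$ is precompact, hence equicontinuous, and the supremum does belong to $X$.

By Lemma 3, after time $t$ these members lie between the two solutions started from $\pm\phi_{t,\tau}$. Only finitely many $t$ are involved, so (U) follows. ∎

### 4.2 Systems

Assume (G). As in [FIZ], we tie the time mesh to the cutoff. Choose $\lambda'>\lambda$ close to $\lambda$. For $R$ a large power of two, let $h_R$ be the largest scale below $R^{-\lambda'}$. For small $\gamma$ we have
$$\mu+(1-\kappa+\gamma)\lambda'<q,$$
and (8) holds with $h_0=h_R$ for all large $R$.

Since $\sum_Rh_R<\infty$, Borel–Cantelli shows that almost surely Proposition 2(a) holds for all large $R$. On intervals of length at most $h_R$, it bounds $Z$ by $\zeta=CR^\mu h_R^{\kappa-\gamma}$. Condition (G) forces $q\le1+\lambda$. Hence
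$$\zeta/h_R=o(R^q),\qquad R^\lambda\zeta=o(R^q),\qquad \zeta=o(R).$$

Suppose $R/8\le\|u\|\le R$ on $[s,t]\subset[-T,T]$. On a subinterval $[s',t']$ of length at most $h_R$, put $y=u-Z_{s',\cdot}[u]$. Then $R/9\le\|y\|\le2R$ and $\|f(u)-f(y)\|=o(R^q)$. For every $B>0$,
$$y(t')=e^{-B(t'-s')}S_{t'-s'}y(s')+\int_{s'}^{t'}e^{-B(t'-r)}S_{t'-r}\big(By(r)+f(u(r))\big)\,dr. \tag{17}$$

For $v\ne0$ we have
$$|Bv+f(v)|\le B|v|+\frac{v\cdot f(v)}{|v|}+\frac{|f(v)|^2}{2B|v|}.$$
Use this where $|y(x)|\ge R/10$, and the triangle inequality elsewhere. For $B$ large, depending on $R$, we obtain
$$\|By+f(y)\|\le B\|y\|+CR-c_1R^q,$$
where $C,c_1>0$ do not depend on $R$.

The semigroup is a contraction in the supremum norm. So (17) and Gronwall's lemma, applied to $e^{B(r-s')}\|y(r)\|$, give
$$\|y(t')\|\le\|y(s')\|+\big(CR-c_1R^q+o(R^q)\big)(t'-s').$$
Sum over at most $1+(t-s)/h_R$ subintervals, each of which adds an error $\zeta$. For all $R\ge R_0(\omega,T)$ we get
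$$\|u(t)\|\le\|u(s)\|+(CR-c_2R^q)(t-s)+R/16. \tag{18}$$

Thus an upcrossing from $R/2$ to $R$ takes time at least $7/(16C)$, independently of $R$ and $u$. Only boundedly many such upcrossings fit into $[-T,T]$. This proves (U).

If $q>1$, the coefficient of $t-s$ in (18) is at most $-c_2R^q/2$ for large $R$. Upcrossings from $R/2$ to $R$ are then impossible. Moreover, a solution of norm at most $R/2$ reaches norm at most $R/4$ within time $CR^{1-q}$. These times are summable over dyadic $R$. So, for every $\varepsilon>0$,
$$\sup\big\{\|u(t)\|:\ u\in\mathcal U\text{ starts in }[-T,t-\varepsilon],\ t\le T\big\}<\infty. \tag{19}$$

## 5. Proof of the theorem

Let $\mathcal U$ consist of the solutions $u^{s,\phi}$ with $s$ rational and $\phi$ in a countable dense subset of $X$. In this section put $u^{s,\phi}(t)=\phi$ for $t<s$.

We work on a Borel set $\Omega_0$ of full measure on which the conclusions of §4 hold. We also require that Proposition 2 holds there, with a random $h_0$, for all integers $R,T$ and along a sequence $\gamma\to0$. Constants may now depend on $\omega$, on $T$ and on a bound for the data.

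**Construction.** By (U) and repeated use of Proposition 2(b),
$$\|u(t)-u'(t)\|\le C\|u(r)-u'(r)\|\qquad(r\le t\le T) \tag{20}$$
for members started in $[-T,r]$. Together with (16), this gives, for $0\le s'-s\le h_0$,
$$\sup_{|t|\le T}\|u^{s,\phi}(t)-u^{s',\phi'}(t)\|\le C\sup_{0\le\varepsilon\le s'-s}\|S_\varepsilon\phi-\phi'\|+C(s'-s)^{\kappa/2}.$$
By strong continuity of $S$, the map $(s,\phi)\mapsto u^{s,\phi}$ sends sequences converging in $\mathbb R\times X$ to Cauchy sequences in $C([-T,T];X)$. It therefore has a continuous extension, which we call $\Phi_{s,\cdot}(\phi)$.

Each trajectory of $\Phi$ is a locally uniform limit of members of $\mathcal U$ started earlier. So (U), (16) and (20) hold for all trajectories, as does (19) when it applies.

The trajectories $\Phi_{s,\cdot}(\phi)$ and $\Phi_{r,\cdot}(\Phi_{s,r}\phi)$ agree at time $r$. By (20) they agree afterwards, which is the flow property.

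Given any other solution $u$, started at $s$, apply the same estimates to $\mathcal U\cup\{u\}$. Then (20) shows that $u=\Phi_{s,\cdot}(u(s))$ almost surely. This proves property 1.

**Differentiability and compactness.** Let $t-s\le h_0$. Approximate the trajectories from $(s,\phi)$ and $(s,\phi')$ by members $u_i,u_i'$ started before $s$. By Proposition 2(c), the operators $J_{s,t}[u_i,u_i']$ converge in norm to an operator $J(\phi,\phi')$, independent of the approximation. It has norm at most $2$ and satisfies
$$\Phi_{s,t}(\phi)-\Phi_{s,t}(\phi')=J(\phi,\phi')(\phi-\phi'),$$
$$\|J(\phi,\phi')-J(\psi,\psi')\|\le C\big(\|\phi-\psi\|+\|\phi'-\psi'\|\big)^{\alpha(1-\gamma)}.$$
Hence $\Phi_{s,t}$ is Fréchet differentiable, with derivative $J(\phi,\phi)$. This derivative is bounded and $\alpha(1-\gamma)$-Hölder on the given ball. Longer intervals follow by composition, and $\gamma$ is arbitrarily small.

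By (16), the image under $\Phi_{s,t}$ of a bounded set lies within $C\varepsilon^{\kappa/2}$ of the image of a ball under $S_\varepsilon$. It is therefore precompact. This proves property 3. If (19) holds, the same argument shows that $\Phi_{s,t}(X)$ is precompact.

**The shift identity.** We use a standard perfection argument; compare [AS]. Set $\Phi_{s,t}=S_{t-s}$ off $\Omega_0$, and put $\Phi^{[r]}_{s,t}(\omega)=\Phi_{s-r,t-r}(\theta_r\omega)$. For each $r$, property 1 and continuity give $\Phi^{[r]}=\Phi$ almost surely.

Let $\Omega_*$ be the set of $\omega$ such that, for Lebesgue-almost every $r$, we have $\theta_r\omega\in\Omega_0$ and $\Phi^{[r]}(\omega)$ equals one and the same flow. A continuous flow is determined by countably many values. So $\Omega_*$ and this common flow are measurable. By Fubini's theorem, $P(\Omega_*)=1$ and the common flow equals $\Phi$ almost surely. Redefine $\Phi$ to be that flow.

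The identity
$$\Phi^{[r]}_{s,t}(\theta_{r'}\omega)=\Phi^{[r+r']}_{s+r',t+r'}(\omega)$$
shows that $\Omega_*$ is shift-invariant and that the shift identity holds everywhere on it. This completes property 2.

**The attractor.** In case (B) with $q>1$, the sets $\overline{\Phi_{-t,0}(X)}$ are nonempty, compact and decreasing in $t>0$. They converge in Hausdorff distance to their intersection $\mathscr A(\omega)$. Continuous maps commute with decreasing intersections of compact sets. Hence $\Phi_{0,r}(\omega)\mathscr A(\omega)=\mathscr A(\theta_r\omega)$ for $r\ge0$. This proves property 4. ∎

**Bounded measurable data.** For $\phi\in L^\infty(D)$ and $t>s$, set
$$\Phi_{s,t}(\phi)=\lim_{\varepsilon\downarrow0}\Phi_{s+\varepsilon,t}(S_\varepsilon\phi).$$
By (16) and (20), the limit exists uniformly on bounded sets and satisfies the flow property. The approximating maps have uniform $C^{1,\alpha'}$ bounds on balls, so the limit is $C^{1,\alpha'}$. The Itô solution from $\phi$ satisfies $\|u(s+\varepsilon)-S_\varepsilon\phi\|\to0$ almost surely, so by (20) it coincides with this limit.

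## References

[AS] L. Arnold, M. Scheutzow, Perfect cocycles through stochastic differential equations, *Probab. Theory Related Fields* 101 (1995).

[CE] P. Collet, J.-P. Eckmann, Extensive properties of the complex Ginzburg–Landau equation, *Comm. Math. Phys.* 200 (1999).

[CFW] A. Chandra, G. de Lima Feltes, H. Weber, A priori bounds for 2-d generalised parabolic Anderson model, arXiv:2402.05544.

[CK] E. Carlen, P. Krée, $L^p$ estimates on iterated stochastic integrals, *Ann. Probab.* 19 (1991).

[Da] R. Dalang, Extending the martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s, *Electron. J. Probab.* 4 (1999).

[DZ] G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, Cambridge University Press, 1992.

[ES] S. Esquivel, F. Schwarzfischer, A priori bounds for the generalized parabolic Anderson model in the full subcritical regime, arXiv:2608.22911.

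[EW] S. Esquivel, H. Weber, A stochastic flow for the stochastic Allen–Cahn equation with multiplicative noise, arXiv:2608.23540.

[FIZ] S. Fang, P. Imkeller, T. Zhang, Global flows for stochastic differential equations without global Lipschitz conditions, *Ann. Probab.* 35 (2007).

[GP] B. Goldys, S. Peszat, On linear stochastic flows, arXiv:2105.04140.

[GV] M. Ghani Varzaneh, Invariant manifolds and stability for singular SPDEs, arXiv:2609.33771.

[HN] R. Hesse, A. Neamţu, Global solutions for semilinear rough partial differential equations, arXiv:2107.13342.

[HP] M. Hairer, É. Pardoux, A Wong–Zakai theorem for stochastic PDEs, *J. Math. Soc. Japan* 67 (2015).

[IS] P. Imkeller, M. Scheutzow, On the spatial asymptotic behavior of stochastic flows in Euclidean space, *Ann. Probab.* 27 (1999).

[Ly] T. Lyons, Differential equations driven by rough signals, *Rev. Mat. Iberoamericana* 14 (1998).

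[Mu] C. Mueller, On the support of solutions to the heat equation with noise, *Stochastics Stochastics Rep.* 37 (1991).

[MZZ] S. Mohammed, T. Zhang, H. Zhao, The stable manifold theorem for semilinear stochastic evolution equations and stochastic partial differential equations, *Mem. Amer. Math. Soc.* 196 (2008).

[Sa] M. Salins, Solutions to the stochastic heat equation with polynomially growing multiplicative noise do not explode in the critical regime, *Ann. Probab.* 53 (2025).

[SZZ] H. Shen, R. Zhu, X. Zhu, Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus, arXiv:2402.19137.

[Wa] J. Walsh, An introduction to stochastic partial differential equations, *Lecture Notes in Math.* 1180, Springer, 1986.

[WZ] A. Wyner, J. Ziv, The rate-distortion function for source coding with side information at the decoder, *IEEE Trans. Inform. Theory* 22 (1976).

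[YO] T. Yamada, Y. Ogura, On the strong comparison theorems for solutions of stochastic differential equations, *Z. Wahrsch. Verw. Gebiete* 56 (1981).
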